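# Compact Shimura varieties have good reduction at every hyperspecial prime

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(\mathbf G,X)$ be a Shimura datum and $p$ a prime. Let $K_p\subset\mathbf G(\mathbb Q_p)$ be hyperspecial, and let $K^p\subset \mathbf G(\mathbb A_f^p)$ be compact open and neat in Pink's sense. Let $E$ be the completion of the reflex field at a place above $p$, and put $S=\mathrm{Sh}_{K_pK^p}(\mathbf G,X)_E$.

Langlands [La] suggested that $S$ has good reduction, and Milne [Mi] conjectured that it has a canonical smooth model. Pappas and Rapoport [PR] conjectured that canonical models, characterized by shtukas, exist at every parahoric level. The best previous results are the following.

* **Abelian type.** Smooth models exist by Kisin [Ki] and Kim–Madapusi [KM], after work of Kottwitz and Vasiu. The Pappas–Rapoport conjecture was proved for Hodge type in [PR, DvHKZ], for almost all data of abelian type by Daniels–Youcis [DY], and for all of them by Mao–Wu [MW].
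* **Pre-abelian type.** Madapusi–Youcis [MY] treat hyperspecial level for $p>2$.
* **General type.** Bakker–Shankar–Tsimerman [BST] and Madapusi–Youcis [MY] prove canonicity for all sufficiently large $p$. Their models come from spreading out, which gives no control of the excluded primes.

We settle the hyperspecial case for all compact Shimura varieties. Let $\mathbf G^c$ be the cuspidal quotient of $\mathbf G$ [DY, §4.1]. Put $G=\mathbf G^c_{\mathbb Q_p}$, and let $\mathcal G$ be the reductive model of $G$ determined by $K_p$. Let $\mathrm{BT}_\infty$ be the stack of *apertures* [GM] attached to $\mathcal G$ and the Hodge cocharacter $\mu$. Apertures are the group-theoretic analogues of $p$-divisible groups.

**Main Theorem.** *Suppose that $S$ is projective. Then $S$ has a smooth projective model $\mathscr S$ over $\mathcal O_E$ with the following properties.*

1. *There is a formally étale map $\widehat{\mathscr S}\to\mathrm{BT}_\infty$ whose étale realization is the canonical $\mathcal G(\mathbb Z_p)$-torsor on $S$.*
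2. *As $K^p$ varies, the prime-to-$p$ Hecke maps extend to finite étale maps. The resulting system is canonical in the sense of Pappas–Rapoport [DY, Definition 4.3].*
3. *Let $V$ be a $\mathbb Q$-representation of $\mathbf G^c$. At every point of $\mathscr S$ over a finite field, the Frobenius polynomials of the $\ell$-adic realizations $(\ell\ne p)$ and of the crystalline realization of $V$ are equal and have rational coefficients.*

There is no condition on $p$ or on the type of $\mathbf G$. So the theorem covers compact Shimura varieties of types $E_6$, $E_7$ and mixed type $D$, even for $p=2$. In particular their étale cohomology is unramified for $\ell\neq p$ and crystalline for $\ell=p$. For $p>3$, [MY] shows that such a model is the Néron model of $S$. We do not treat non-compact Shimura varieties or other parahoric levels.

**Method.** We construct the residue discs of $\mathscr S$ before constructing $\mathscr S$. At a crystalline point, the de Rham connection gives a formal map to $S$ from the deformation space of an aperture. We show that this map is given by bounded power series. At ordinary points this follows from the Hecke action at $p$ (§§3–4). A maximum principle for the Hodge–Tate period map transfers the bound to all points (§5). We then algebraize the discs, descend them and glue them (§§6–9).

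Several ideas are borrowed. Lemma 3.1 is a uniform, geometric form of arguments of Berger [Be] and Shimizu [Sh]. Sections 4 and 5 are nonlinear versions of Dwork's trick and Dwork's transfer principle. Proposition 5.1 is modelled on the local maximum principles of Rossi and Słodkowski. The graph argument in §8 follows Pappas's proof of uniqueness of canonical models. Canonical lifts in exceptional type were studied in [BST, MY].

## 2. Background

Put $d=\dim S$ and $H=\mathcal G(\mathbb Z_p)$. We assume $d>0$, since the toral case is known. The canonical bundle $\omega$ of $S$ is ample.

Throughout, $k$ is an algebraically closed extension of the residue field of $E$. The field $L$ is a finite extension of $W(k)[1/p]$, with ring of integers $\mathcal O$, and $C$ is a complete algebraically closed extension of $L$. We write $W=W(\overline{\mathbb F}_p)$ and $\breve E=W[1/p]$. Analytic spaces and diamonds are given their Berkovich topology.

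### 2.1. De Rham torsors

Let $\mathrm{Fl}$ be the flag variety of Hodge–Tate filtrations of type $\mu$. It has dimension $d$. Put $\mathfrak F=[H\backslash \mathrm{Fl}]$. A map $Y\to\mathfrak F$ is an $H$-torsor $Y_\infty\to Y$ with an equivariant map $\pi:Y_\infty\to\mathrm{Fl}$. This is the same as a shtuka of type $\mu$ in characteristic zero [PR, §2.5].

Modification along $\pi$ gives a $G$-bundle $\mathcal E$ on the relative Fargues–Fontaine curve. Its fibre at $\infty$ is a filtered $G$-torsor. Since $\mu$ is minuscule, $\mathcal E$ and this filtration recover the associated $G(\mathbb Q_p)$-torsor and $\pi$.

Let $Y$ be a smooth rigid space over $E$ or $L$, with a de Rham $H$-torsor $\mathbb P$ of type $\mu$. It determines a filtered $G$-torsor $\mathcal P$ with flat connection, and a map $Y\to\mathfrak F$ [PR, §2.6]. The fibre of $\mathcal E$ at $\infty$ is $\mathcal P$. For a representation $V$, the completion of $\mathcal E(V)$ at $\infty$ is
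$$\mathbb M_0=(\mathcal P(V)\otimes\mathcal O\mathbb B_{\rm dR}^+)^{\nabla=0}.$$
We call $\mathbb P$ *versal* if its Kodaira–Spencer map $T_Y\to\mathrm{gr}^{-1}\mathrm{ad}\,\mathcal P$ is an isomorphism. In that case the Hodge–Tate comparison identifies $T_Y(1)$, pulled back to $Y_\infty$, with $\pi^*\mathfrak u$. Here $\mathfrak u_z$ is the nilradical of the Lie algebra of the stabilizer of $z$.

The canonical torsor $\mathbb P_S$ on $S$ is de Rham and versal [LZ, DLLZ]. The group $\mathbf G(\mathbb Q_p)$ acts on its total space $S_\infty$, compatibly with $\pi$ and with the connection. We write this action on the left.

**Lemma 2.1.** *Let $Y,Y'$ be smooth separated rigid spaces with de Rham torsors, with $Y$ connected and $\mathbb P_{Y'}$ versal. A pair consisting of $g:Y\to Y'$ and $\iota:g^*\mathbb P_{Y'}\simeq\mathbb P_Y$ is determined by its value at one classical point.*

*Proof.* The map $\iota$ gives an isomorphism of filtered flat torsors. So $g$ commutes with the formal period maps at the point. The period map of $Y'$ is a formal isomorphism, so this determines $g$ formally, hence everywhere. Then $\iota$ is determined by connectedness. ∎

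### 2.2. Apertures

We use the following results.

**(A1)** [GM, IKY] One has $\mathrm{BT}_\infty=\varprojlim\mathrm{BT}_n$. The $\mathrm{BT}_n$ are quasi-compact smooth $p$-adic formal Artin stacks with affine diagonal, and the transition maps are smooth and surjective. An aperture has an étale realization, a shtuka, a filtered flat $\mathcal G$-torsor and an $F$-isocrystal. Over a smooth formal scheme or a power series ring, the étale realization is crystalline, and these objects are related as in §2.1. The map to $\mathrm{BT}_\infty$ is formally étale exactly when the integral Kodaira–Spencer map is an isomorphism; we then call the aperture *versal*. An aperture over $k$ has a universal deformation over $R=W(k)[[s_1,\dots,s_d]]$. It is versal, and it is defined over $R$ with its $p$-adic topology.

**(A2)** The étale realization is fully faithful over the bases in (A1) [MY]. Every crystalline $H$-torsor of type $\mu$ over $L$ comes from an aperture over $\mathcal O$ [BS, IKY].

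**(A3)** [GM, MY, Wo] A versal aperture gives a formally smooth map from the special fibre to the stack of $\mathcal G$-zips. The open dense stratum is the $\mu$-ordinary one; we say simply *ordinary*. An aperture over $k$ is ordinary exactly when its isocrystal is the maximal element of the Kottwitz set of $\mu$. All ordinary apertures over $k$ are isomorphic.

**(A4)** [It, Theorem 5.3.5; IKY] The formal completions of the integral local Shimura varieties for $(\mathcal G,\mu)$ are represented by the rings $R$, compatibly with their shtukas.

**(A5)** Consider a smooth formal scheme over a complete discrete valuation ring of mixed characteristic with perfect residue field. A local system on its generic fibre is crystalline if it is crystalline at all classical points reducing into a Zariski dense set of closed points [GY, Theorem 1.1 and the following remark]. Over such a base, or over a power series ring, crystalline local systems are equivalent to analytic prismatic $F$-crystals [GR, DLMS]. They therefore have finite reflexive Breuil–Kisin modules. A crystalline $H$-torsor of type $\mu$ comes from an aperture if this module is locally free for one faithful representation [IKY]. (The type can be checked on the generic fibre, since a minuscule Schubert cell is closed.)

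Let $k'\supset\operatorname{Frac}k[[s]]$ be algebraically closed. The Frobenius lift $s\mapsto s^p$ gives a map $R\to W(k')$, and Taylor expansion gives
$$R\longrightarrow W(k')[[s']],\qquad s\mapsto[s]+s'. \tag{2.1}$$
This map preserves Gauss norms and carries $\partial/\partial s_i$ to $\partial/\partial s'_i$. The pulled-back aperture is versal. By (A3), it is the universal deformation of the ordinary aperture over $k'$.

## 3. Uniformization on small balls

Let $t=\log[\varepsilon]$ be Fontaine's element.

**Lemma 3.1.** *Given $d$ and $h$, there are $n_0$ and $r_0>0$ with the following property. Let $\mathbb L$ be a $\mathbb Z_p$-local system, trivial modulo $p^{n_0}$, on the closed unit polydisc of dimension $d$ over $C$. Put $\mathbb M=\mathbb L\otimes\mathbb B_{\rm dR}^+$. Let $t^h\mathbb M\subset\mathbb M_0\subset t^{-h}\mathbb M$ be a lattice with a basis of global sections, and let $\mathcal E$ be the corresponding modification. Then on the ball $B'$ of radius $r_0$ about $0$ there is a unique isomorphism from the constant family $\mathcal E_0$ to $\mathcal E$ that is the identity at $0$.*

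*Proof.* Fix a closed annulus $Y_I$ in the Frobenius cover of the Fargues–Fontaine curve of $C^\flat$, with two consecutive zeros of $t$ in its interior. Let $\Lambda$ be its ring of functions and $\mathbb B_I$ the corresponding period sheaf.

On a ball $B'$, the Poincaré lemma gives $H^0(B',\mathbb B_{\rm dR}^+)=B_{\rm dR}^+(C)$. So sections of $\mathbb M_0[1/t]$ are constant. A section of $\mathbb L\otimes\mathbb B_I[1/t]$ over $B'$ is determined by its expansion at a zero of $t$, and hence by its value at $0$. It lies in $\mathcal E$ if that value lies in $\mathcal E_0$. The same holds for tensor constructions, and on any subannulus containing a zero of $t$.

It therefore suffices to find sections of $\mathbb L\otimes\mathbb B_I[1/t]$ on a ball of uniform radius whose values at $0$ form a basis. Indeed, we then obtain $\mathcal E_0\to\mathcal E$ on $Y_I$. This map commutes with Frobenius by uniqueness, and the same construction for the dual gives its inverse.

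Restrict to the torus $\mathbb T=\{|T_i|=1\}$, where the $T_i-1$ are the coordinates of the polydisc. Let $\mathbb T_\infty$ be its perfectoid cover, with group $\Gamma=\mathbb Z_p^d$ and generators $\gamma_i$. Then
$$\mathbb B_I(\mathbb T_\infty)=\Lambda\langle X^{\pm1/p^\infty}\rangle,\qquad X=[T^\flat].$$
By almost purity, $(\mathbb L\otimes\mathbb B_I)(\mathbb T_\infty)$ has a basis on which $\Gamma$ acts by matrices as close to $1$ as we wish, once $n_0$ is large. The operator $\gamma_i-1$ multiplies $X^a$ by $[\varepsilon^{a_i}]-1$. This element has a uniformly bounded inverse in $\Lambda$ when the denominator of $a_i$ exceeds some $p^m$ depending only on $I$. The Tate–Sen iteration [BC, §3] therefore gives a basis on which $\Gamma$ acts by matrices close to $1$ with entries in $\Lambda\langle X^{\pm1/p^m}\rangle$. Let $V_m$ be its span over this ring. The operators $\nabla_i=\log\gamma_i$ on $V_m$ have uniformly bounded norm.

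Let $e$ be one of the basis vectors. At a zero of $t$, expand $e$ in the invariant basis of $\mathbb M_0$ and in the monomials $X^a$. The operator $\nabla_i$ multiplies the coefficient of $X^a$ by a rational multiple of $t$. Hence $\nabla^\alpha e$ lies in $t^{|\alpha|-h}\mathbb M_0\subset t^{|\alpha|-2h}\mathbb M$ at every zero of $t$. It follows that
$$e_\alpha:=t^{2h-|\alpha|}\nabla^\alpha e\in V_m.$$
Division by $t$ is bounded on $tV_m$. So $\|e_\alpha\|\le c^{|\alpha|+1}$ with a uniform constant $c$. Consequently
$$t^{-2h}\sum_\alpha\frac{(-\log X)^\alpha}{\alpha!}\,e_\alpha$$
converges on the open subgroup $\{|T^\flat-1|\le r'\}$ of $\mathbb T_\infty$, for a uniform small $r'$. By Taylor's formula the sum is invariant under the stabilizer of this subgroup in $\Gamma$. It therefore descends to a ball of uniform radius. Its value at the centre is that of $e$. ∎

By uniqueness, the isomorphism of Lemma 3.1 respects tensors. So the lemma applies to $G$-bundles.

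Fix a deformation ring $R$ as in (A1), with its torsor $\mathbb P_R$. Let $D$ be the open unit polydisc attached to $R$. Let $\overline D=\operatorname{Spa}(R[1/p],R)$, with the $p$-adic topology on $R$. This space is compact. It receives a map from $D$ and contains the Gauss point $\eta$. Put
$$Z=S\times_{\mathfrak F}\overline D,\qquad Z_D=S\times_{\mathfrak F}D.$$
The space $Z$ is compact because $S$ is proper. An $L$-point of $Z_D$ is a triple $(x,y,\iota)$ with $x\in S(L)$, $y\in D(L)$ and $\iota:x^*\mathbb P_S\simeq y^*\mathbb P_R$.

Over the scheme $S\times_E\operatorname{Spec}R[1/p]$, let $Y_n$ be the finite étale scheme of isomorphisms between $\mathbb P_S$ and $\mathbb P_R$ modulo $p^n$. Let $I_n\to Y_n$ be the scheme of isomorphisms between the two filtered de Rham torsors. There are compatible maps $Z\to I_n$. So regular functions on $I_n$ give bounded functions on $Z$. On $I_n$, the Kodaira–Spencer maps identify $\omega$ with the trivial bundle generated by $ds_1\wedge\dots\wedge ds_d$. Thus sections of $\omega^m$ on $Y_n$ are functions on $I_n$.

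By versality, $\partial/\partial s_i$ lifts uniquely to a vector field $\partial_i$ on $I_n$ along which the universal isomorphism is horizontal. These fields commute, and they project to a basis of $T_S$.

Call a section $\zeta$ of $Z_D$ over an open subset of $D_C$ *horizontal* if it induces a horizontal isomorphism of de Rham torsors. If $\zeta(y)=z$ and $h\in\mathcal O(I_n)$, then near $y$
$$h\circ\zeta=\sum_\alpha\frac{\partial^\alpha h}{\alpha!}(z)\,(s-y)^\alpha. \tag{3.1}$$
On a connected open set, a horizontal section is determined by one value.

**Proposition 3.2.** *There is $r>0$, depending only on $S$ and $R$, such that every $z=(x,y,\iota)\in Z_D(C)$ lies on a horizontal section over the closed ball $B(y,r)$.*

*Proof.* Cover $Z$ by finitely many compact sets that map into affine opens of $I_0$. The $\partial_i$ send generators of these affine $R[1/p]$-algebras to polynomials in the generators. So $|\partial^\alpha a(z)|\le c^{|\alpha|+1}$ for each generator $a$, uniformly in $z$. The formal flow of the $\partial_i$ therefore converges on a ball of uniform radius. It gives a map $g$ from this ball to $S_C$, and a horizontal filtered isomorphism $g^*\mathcal P_S\simeq\mathcal P_R$. The diameter of the image of $g$ tends uniformly to zero with the radius.

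On a fixed neighbourhood of the diagonal of $S\times S$, parallel transport converges, and the two pullbacks of $\mathbb P_S$ modulo $p^{n_0}$ are isomorphic. The same holds for $D$ on a set $|s-s'|\le r_1$, because its connection and covers are defined over $R[1/p]$. The sheaf $\mathbb M_0$ depends only on the flat bundle. So, after a uniform shrinking, Lemma 3.1 applies to both $g^*\mathcal E_S$ and $\mathcal E_R$.

The isomorphism $\iota$ thus extends to $g^*\mathcal E_S\simeq\mathcal E_R$ on a ball $B(y,r)$. At $\infty$ this extension is parallel transport, which preserves the filtrations by construction of $g$. It therefore identifies the $G(\mathbb Q_p)$-torsors and the maps $\pi$. It identifies the $H$-torsors at $y$, hence on the whole ball. ∎

## 4. The ordinary locus

Choose a Borel subgroup of $\mathcal G$ over $\mathbb Z_p$, and let $z_0\in\mathrm{Fl}(E)$ be its fixed point. The stabilizer of $z_0$ in $G(\mathbb Q_p)$ is $Q(\mathbb Q_p)$ for a standard parabolic $Q=MN$. The filtration $z_0$ is split by a representative $\mu_0$ of $\mu$ that is defined over $\mathcal O_E$ and central in $M$. We use the same letters for the corresponding objects of $\mathbf G_{\mathbb Q_p}$.

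By the Hodge–Newton decomposition, the locus in $\mathrm{Fl}$ where $\mathcal E$ is ordinary is $G(\mathbb Q_p)z_0=Hz_0$. Indeed, the Harder–Narasimhan reduction of the ordinary bundle induces a parabolic reduction of the trivial bundle. Semistability forces the latter to have degree zero, hence to be $\mathbb Q_p$-rational, and forces the point of $\mathrm{Fl}$ to be its fixed point. So the ordinary locus $\mathfrak F^{\rm ord}$ is the classifying stack of $Q(\mathbb Z_p)$. Its preimage in $S$ is the closed subdiamond
$$S^{\rm ord}=Q(\mathbb Z_p)\backslash\pi^{-1}(z_0).$$

Let $\tau\in\mathbf G(\mathbb Q_p)$ be the value at $p$ of a rational cocharacter that is central in $M$ and positive on $N$. Conjugation by $\tau$ maps $Q(\mathbb Z_p)$ onto a subgroup of finite index. This defines a finite étale endomorphism $\varphi$ of $\mathfrak F^{\rm ord}$. The action of $\tau$ on $\pi^{-1}(z_0)$ defines an endomorphism $\varphi$ of $S^{\rm ord}$ over $E$. The square formed by these two endomorphisms is cartesian.

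For the rest of this section, $R$ is the deformation ring of the ordinary aperture.

**Lemma 4.1.** *After replacing $\tau$ by a power, there is a finite étale map $\Phi:D\to D$ over $W(k)[1/p]$, lying over $\varphi$, with the following properties.*

1. *The map $D\to D\times_{\mathfrak F^{\rm ord},\varphi}\mathfrak F^{\rm ord}$ is an open and closed immersion.*
2. *$\Phi$ comes from a finite endomorphism of $R$, and $d\Phi\equiv0\pmod p$.*

*Proof.* The ordinary affine Deligne–Lusztig variety has dimension zero. By (A3) and (A4), the ordinary local Shimura variety is therefore a disjoint union of copies of $D$. Its Hecke action defines an endomorphism as above. Restricting this to one component gives $\Phi$ and (1).

The coordinates of $\Phi$ have absolute value less than $1$ on $D$, so they lie in the maximal ideal of $R$. Suppose that $\Phi^*$ is not finite. Then some nonconstant local map $R\to k[[u]]$ kills all $\Phi^*s_i$. Lift it to $W(k)[[u]]$ and put $u=p^{1/j}$. We get points tending to the boundary of $D$ whose images satisfy $|s|\le|p|$. This contradicts the finiteness of $\Phi$ on $D$.

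Give $T_D(1)=\pi^*\mathfrak u$ the norm coming from $\operatorname{Lie}\mathcal G$. Since $\overline D$ is compact, this norm is uniformly equivalent to the coordinate norm. The derivative of $\Phi$ is $\operatorname{Ad}\tau$ on $\mathfrak u_{z_0}\subset\operatorname{Lie}N$, which has norm at most $|p|$. So some iterate of $\Phi$ has derivative divisible by $p$. ∎

Taylor's formula now gives
$$|\Phi(y)-\Phi(y')|\le\max\bigl(|p|\,|y-y'|,\ |y-y'|^2\bigr). \tag{4.1}$$
The cartesian square shows that $(\varphi,\Phi)$ induces an isomorphism
$$Z_D\simeq\Phi^*Z_D. \tag{4.2}$$
Pullback by (4.2) preserves horizontal sections.

**Proposition 4.2.** *If $R$ is ordinary, every $z\in Z_D(C)$ lies on a horizontal section over all of $D_C$.*

*Proof.* Let $z$ lie over $y$. Apply Proposition 3.2 to $(\varphi,\Phi)^n(z)$ and pull back by (4.2). We get a horizontal section through $z$ over $\Phi^{-n}B(\Phi^ny,r)$. By (4.1), for each $\rho<1$ this set contains $B(y,\rho)$ once $n$ is large. These sections glue by uniqueness. ∎

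## 5. The maximum principle and residue discs

Now $R$ is again arbitrary.

**Proposition 5.1.** *Let $B$ be the closed unit disc over $C$, with a map $B\to D_C$. Every function on $S\times_{\mathfrak F}B$ attains its maximum modulus above the Gauss point of $B$.*

*Proof.* Write $S_{\infty,C}\times B_\infty=\varprojlim X_m$, with $X_m$ finite étale over $S_C\times B$. Let $\widetilde Z\subset\varprojlim X_m$ be the compact locus where the two maps to $\mathrm{Fl}$ agree. It suffices to prove the statement for the algebra $\mathcal A$ of all functions on $\widetilde Z$.

The bundle $\omega$ is ample on $X_m$ relative to the affinoid $B$, and it is trivial on $\widetilde Z$. So the functions $|a|$, for $a\in\mathcal A$, separate the points of $\widetilde Z$. By the theorem of Shilov and Bauer [Ba], a multiplicatively closed separating family of this kind has a smallest closed subset $\Sigma$ on which all its members attain their maxima. We show that $z\notin\Sigma$ if $z$ does not lie above the Gauss point.

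Since $S$ is proper, the image of $z$ in $X_m$ is an interior point in Berkovich's sense. For large $m$, choose an affinoid $A\subset X_m$ having this point in its interior, such that both period maps send the preimage of $A$ into one chart $\mathbb A^d\subset\mathrm{Fl}$. Enlarge the tower over $A$ to an affinoid perfectoid tower $A_\infty=\varprojlim A_j$ of finite étale covers.

The preimage $Z'$ of $\widetilde Z$ in $A_\infty$ is the zero set of a $d$-tuple $g$ of functions. The ring $\varinjlim\mathcal O(A_j)$ is dense in $\mathcal O(A_\infty)$, and the latter has dense image in $\mathcal O(Z')$ [Sc, §II.2]. We claim that every function $a$ on $Z'$ attains its maximum above the Berkovich boundary $\partial A$.

By density we may assume $a\in\mathcal O(A_j)$. Let $z'\in Z'$ and $\epsilon>0$. After increasing $j$, choose $g'\in\mathcal O(A_j)^d$ with $\|g-g'\|\le\epsilon$. Extend $C$ so that $z'$ becomes rational. Since $\dim A_j=d+1$, the fibre $\{g'=g'(z')\}$ has an irreducible component of positive dimension through $z'$. On this component $|a|$ attains its maximum at a Shilov point. That point is a boundary point, so it lies above $\partial A$.

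We have found a point of $A_\infty$ above $\partial A$ where $|g|\le\epsilon$ and $|a|\ge|a(z')|$. Letting $\epsilon\to0$ and using compactness proves the claim.

Thus removing from $\widetilde Z$ the open preimage of $A\setminus\partial A$ does not lower any maximum. Hence $z\notin\Sigma$. ∎

**Theorem 5.2.** *For every $h\in\mathcal O(I_n)$ and every multi-index $\alpha$,*
$$\sup_{Z_D}\left|\frac{\partial^\alpha h}{\alpha!}\right|\le\sup_Z|h|.$$

*Proof.* For $y\in\overline D$, let $m(y)$ be the maximum of $|\partial^\alpha h/\alpha!|$ on the fibre $Z_y$, and zero if the fibre is empty. This function is upper semicontinuous because $Z$ is compact.

After extending scalars, any point of $Z_\eta$ lies above the centre of the ordinary disc (2.1). Proposition 4.2, formula (3.1) and Cauchy's inequality give $m(\eta)\le\sup_Z|h|$.

Let $y\in D(C)$ and $|y|<\rho<1$. Let $\eta_\rho$ be the Gauss point of the polydisc of radius $\rho$. After enlarging $C$, choose $y'\in D(C)$ above $\eta_\rho$. The line $\lambda\mapsto y+\lambda(y'-y)$, for $|\lambda|\le1$, sends its Gauss point to $\eta_\rho$. So $m(y)\le m(\eta_\rho)$ by Proposition 5.1. As $\rho\to1$ we have $\eta_\rho\to\eta$ in $\overline D$. Hence $m(y)\le m(\eta)$. ∎

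Put $R_{\mathcal O}=R\otimes_{W(k)}\mathcal O$. A **disc over $\mathcal O$** consists of a deformation ring $R$, a morphism of $E$-schemes
$$f:\operatorname{Spec}R_{\mathcal O}[1/p]\to S,$$
and an isomorphism $f^*\mathbb P_S\simeq\mathbb P_R$. A disc gives a horizontal section of $Z_D$ over $D_L$. The map $D_L\to S_L$ is étale by versality.

**Theorem 5.3.** *Every $L$-point of $Z_D$ lies on a unique disc over $\mathcal O$. In particular, every crystalline point of $S(L)$ has the form $f(y)$ for a disc $f$ and some $y\in D(L)$. Two discs whose images share a classical point are isomorphic, by an isomorphism induced from their apertures over $k$.*

*Proof.* Let $z=(x,y,\iota)$. By Theorem 5.2, the series on the right of (3.1) has bounded coefficients, so it lies in $R_{\mathcal O}[1/p]$. This gives compatible $R$-algebra maps $\mathcal O(I_n)\to R_{\mathcal O}[1/p]$.

Let $F_0,\dots,F_m$ be sections of a power of $\omega$ that embed $S$ in projective space. Let $\Omega\subset\operatorname{Spec}R_{\mathcal O}[1/p]$ be the open set where their images do not all vanish. It contains $y$. Since $\omega$ is ample on each $Y_n$, we obtain compatible maps $\Omega\to Y_n$. These amount to a map $f:\Omega\to S$ with an isomorphism $f^*\mathbb P_S\simeq\mathbb P_R$.

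This defines a horizontal section of $Z_D$ through $z$ on the connected dense open set $\Omega\cap D_L$. On the compact space $Z$, the function $\max_j|F_j|$ is bounded below by a positive constant. By continuity, the images of the $F_j$ have no common zero on $D_L$. The closed points of $\operatorname{Spec}R_{\mathcal O}[1/p]$ are the classical points of $D_L$. So $\Omega$ is the whole spectrum.

The other assertions follow from (A2), the universal property of $R$, and Lemma 2.1. ∎

If $f$ is an ordinary disc, Theorem 5.3 and (4.2) give a disc $\varphi(f)$ with $f=\Phi^*\varphi(f)$ as sections. In particular $\varphi\circ f=\varphi(f)\circ\Phi$.

## 6. Algebraization of discs

Let $f$ be a disc over $\mathcal O$. Let $\mathcal O_E\subset\mathcal O_0\subset\mathcal O$ be a complete discrete valuation ring with perfect residue field $k_0$, having a uniformizer $\varpi$ in common with $\mathcal O$. Let $\mathfrak K$ be the completion of $\operatorname{Frac}R_{\mathcal O}$ for the Gauss valuation $v$.

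The map $f$ embeds the function field of a component of $S_{\mathcal O_0[1/p]}$ in $\mathfrak K$. Let $K(f)$ be its closure.

**Proposition 6.1.** *The valuation induced on this function field is divisorial, and*
$$\widehat\Omega^1_{\mathcal O_{K(f)}/\mathcal O_0}\otimes\mathcal O_{\mathfrak K}\longrightarrow\bigoplus_i\mathcal O_{\mathfrak K}\,ds_i \tag{6.1}$$
*is an isomorphism.*

*Proof.* The field $K(f)$ has uniformizer $\varpi$. Its residue field $\kappa$ has transcendence degree at most $d$ over $k_0$. The source of (6.1) is free of rank $\dim_\kappa\Omega^1_\kappa\le\operatorname{trdeg}\kappa$. Since $f$ is étale, (6.1) is surjective after inverting $p$. So the rank and the transcendence degree both equal $d$, and the valuation is divisorial. Its valuation ring is essentially smooth over $\mathcal O_0$.

Let $\delta(f)\ge0$ be the valuation of the determinant of (6.1). Composing with (2.1) changes neither $K(f)$ nor $\delta(f)$. So we may assume that $f$ is ordinary. Put $f_n=\varphi^n(f)$, $K_n=K(f_n)$ and $\delta_n=\delta(f_n)$.

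*The $\delta_n$ are bounded.* At a point of $Z$, choose $i$ with $|F_i|$ maximal, and consider the $d\times d$ minors of the matrix $(\partial_l(F_j/F_i))$. One of them is nonzero. By compactness, the largest is bounded away from zero on $Z$. At the Gauss point of $f_n$, this bounds $\delta_n$.

*The $\delta_n$ are nondecreasing.* Let $a,b:S'\to S$ be the finite étale Hecke correspondence of $\tau$. Over $S^{\rm ord}$ the map $a$ has a canonical section $c$, and $\varphi=b\circ c$. The lift $c\circ f_n$ is a section over $D_L$ of a finite étale cover of $\operatorname{Spec}R_{\mathcal O}[1/p]$. It is algebraic, because functions integral over $R_{\mathcal O}$ are bounded. It sends the Gauss point into the closed set $c(S^{\rm ord})$, where $a$ preserves completed residue fields.

Thus $b$ induces a finite extension $K_{n+1}\to K_n$, compatible with the finite extension $\Phi^*:\mathfrak K\to\mathfrak K$. By Lemma 4.1(1), the resulting map
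$$B:=\mathcal O_{K_n}\otimes_{\mathcal O_{K_{n+1}}}\mathcal O_{\mathfrak K}\longrightarrow\mathcal O_{\mathfrak K},\qquad u\otimes u'\mapsto u\,\Phi^*u' \tag{6.2}$$
is surjective after inverting $p$.

Let $J$ and $\mathfrak d$ generate the differents of $K_n/K_{n+1}$ and of $\Phi^*$. Both are Jacobian determinants, so the chain rule gives
$$v(J)-v(\mathfrak d)=\delta_{n+1}-\delta_n.$$
The trace dual of $B$ is $J^{-1}B$. It contains the trace dual of the normalization of $B$, and the target of (6.2) is a factor of that normalization. Hence $J\mathfrak d^{-1}\mathcal O_{\mathfrak K}$ lies in the image of (6.2). So $\delta_{n+1}\ge\delta_n$, and equality implies that (6.2) is surjective.

The $\delta_n$ lie in a discrete group, so they are eventually constant. For large $n$, the map (6.2) is therefore surjective. Since $d\Phi\equiv0\pmod p$, the differentials of elements of $\mathcal O_{K_n}$ then generate the target of (6.1). Thus $\delta_n=0$, and so $\delta_0=0$. ∎

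**Lemma 6.2.** *Let $P$ be a smooth $\mathcal O_0$-scheme, with a map $F:P[1/p]\to S$ and a point $u\in P(k)$. Put $A=\widehat{\mathcal O}_{P_{\mathcal O},u}$. Suppose that $F^*\mathbb P_S$ comes from an aperture over $A$. Then it comes from an aperture on a neighbourhood of the image of $u$ in $\widehat P$.*

*Proof.* We may assume that $P$ is affine with irreducible special fibre. Write $A=\mathcal O[[z]]$ using étale coordinates. As in (2.1), form $A\to\mathcal O'[[z']]$, where $\mathcal O'=\mathcal O\otimes_{W(k)}W(k')$. The target is the completed local ring of $P_{\mathcal O'}$ at a $k'$-point $u'$ that is generic over $k$.

All classical points reducing to $u'$ are therefore crystalline. The same holds for the conjugates of $u'$ under $\operatorname{Aut}(k'/k_0)$, which are Zariski dense. By (A5), the torsor is crystalline on $\widehat P_{\mathcal O'}$. So it is crystalline at every classical point of $\widehat P$, and hence on $\widehat P$.

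Take its Breuil–Kisin module for a faithful representation. Its flat base change to the Breuil–Kisin prism of $A$ is the module of the given aperture, by the equivalence in (A5). So it is free near $u$, and (A5) applies. ∎

A **family** over $\mathcal O_0$ is a smooth affine $\mathcal O_0$-scheme $P$, with a map $F:P[1/p]\to S$ and an aperture on $\widehat P$ realizing $F^*\mathbb P_S$. It is a **chart** if $F$ is étale and the aperture is versal. The completed local rings of a chart at $k$-points are discs.

**Proposition 6.3.** *Every disc $f$ over $\mathcal O$ factors through a family over $\mathcal O_0$. If $k$ is algebraic over $k_0$, then $f$ is a completed local ring of a chart over $\mathcal O_0$.*

*Proof.* By Proposition 6.1, there is a smooth $\mathcal O_0$-model $\mathscr X$ of $S_{\mathcal O_0[1/p]}$ and an element $g\in R_{\mathcal O}\setminus\varpi R_{\mathcal O}$ such that $f$ extends to
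$$\Omega=\operatorname{Spec}R_{\mathcal O}\setminus V(\varpi,g)\longrightarrow\mathscr X,$$
and the $\partial/\partial s_i$ give a basis of $f^*T_{\mathscr X}$. The complement of $\Omega$ has codimension at least two, so $\mathcal O(\Omega)=R_{\mathcal O}$.

By Popescu's theorem, $R_{\mathcal O}$ is a filtered colimit of smooth $\mathcal O_0[s]$-algebras. So there are a smooth affine $\mathcal O_0[s]$-scheme $P$ on which $g$ is defined, a map $i:\operatorname{Spec}R_{\mathcal O}\to P$, and a map $F:P\setminus V(\varpi,g)\to\mathscr X$ with $F\circ i=f$. Let $u\in P(k)$ be the image of the closed point. Write $\widehat{\mathcal O}_{P_{\mathcal O},u}=R_{\mathcal O}[[w]]$, with $i$ given by $w=0$.

We construct a retraction $r:\operatorname{Spec}R_{\mathcal O}[[w]]\to\operatorname{Spec}R_{\mathcal O}$ with $F=f\circ r$. Suppose that this equality holds modulo $(w)^n$. The discrepancy modulo $(w)^{n+1}$ is a section of $f^*T_{\mathscr X}\otimes(w)^n/(w)^{n+1}$ on $\Omega$. Its coefficients in the basis $\partial/\partial s_i$ lie in $R_{\mathcal O}$. So we can remove it by changing the $r^*s_i$ by elements of $(w)^n$. In the limit, $F=f\circ r$ on $\operatorname{Spec}R_{\mathcal O}[[w]][1/p]$, by Krull's intersection theorem.

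Pulling back the universal aperture by $r$ verifies the hypothesis of Lemma 6.2. So $P$ becomes a family after shrinking.

If $k$ is algebraic over $k_0$, choose a smooth $d$-dimensional slice $U$ through $u$ that is tangent to $i$. It can be defined over a finite unramified extension of $\mathcal O_0$. The map $r$ identifies its completed local ring with $R_{\mathcal O}$. After shrinking, $U$ is the required chart. ∎

## 7. Discs are defined over $W$

From now on $k=\overline{\mathbb F}_p$, unless stated otherwise.

**Lemma 7.1.** *Every point of $S(\overline E)$ is potentially crystalline, and so lies on a disc.*

*Proof.* Let $x\in S(L_0)$ with $L_0/E$ finite. Choose a lift $\tilde x\in S_\infty$, with Galois representation $\rho$. By the $p$-adic monodromy theorem [Be], we may assume that $\rho$ is semistable. Suppose that its monodromy operator $\mathcal N$ is nonzero.

The element $\mathcal N$ spans a sub-$(\varphi,N)$-module of slope $-1$ in $D_{\rm st}(\operatorname{Lie}G)$. The Hodge filtration has no jumps below $-1$, so this submodule is weakly admissible. It corresponds to a Galois-stable line $\mathbb Q_pe\subset\operatorname{Lie}G$, where $e$ is proportional to $\mathcal N$ under the comparison isomorphism. Let $\lambda$ be a Jacobson–Morozov cocharacter for the nilpotent element $e$, lifted to $\mathbf G_{\mathbb Q_p}$. Then $\rho$ takes values in the parabolic attached to $\lambda$.

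The conjugates $\rho_n=\lambda(p)^n\rho\lambda(p)^{-n}$ converge to the Levi projection $\rho_\infty$. This is crystalline, since $\mathcal N$ acts by zero on the graded pieces. After enlarging $L_0$, all $\rho_n$ take values in $H$. The points $\lambda(p)^n\tilde x$ then lie above points $x_n\in S(L_0)$.

By compactness, a subsequence of the $x_n$ converges to a point $x_\infty\in S(L_0)$ with representation $\rho_\infty$. The disc through $x_\infty$ shows that all nearby $L_0$-points are crystalline. So some $\rho_n$ is crystalline, a contradiction. ∎

**Lemma 7.2.** *Every ordinary disc is defined over $W$. If $L_0/E$ is finite and $x\in S^{\rm ord}(L_0)$, then a subsequence of the points $\varphi^n(x)$ converges to a special point.*

*Proof.* Every disc contains a point of $S(\overline E)$, since its image is open. By Lemma 7.1, it therefore suffices to consider an ordinary disc $f$ together with a point $x\in S(L_0)$ on it.

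The orbit $\varphi^n(x)$ has a limit point in $S(L_0)$. A disc through this limit point contains $\varphi^n(x)$ and $\varphi^{n+a}(x)$ for some $n$ and some $a>0$. Put $g=\varphi^n(f)$. By Theorem 5.3, the discs $g$ and $\varphi^a(g)$ are isomorphic. So
$$\varphi^a\circ g=g\circ j\circ\Phi^a$$
for an automorphism $j$ of $R$. By (4.1), $j\Phi^a$ has a fixed point attracting all of $D$. Its image $x_0$ is fixed by $\varphi^a$ and is a limit of points of the orbit of $x$.

Identify an algebraic closure of $\breve E$ with $\mathbb C$ over the reflex field. Lift $x_0$ to a point $[h,b]$ of infinite level with Hodge–Tate period $z_0$. Since $\varphi^ax_0=x_0$, there is $\gamma\in\mathbf G(\mathbb Q)$ fixing $h$ such that $\gamma'=b_p^{-1}\gamma b_p$ lies in $\tau^aQ(\mathbb Z_p)$ modulo the centre. The derivative of $\varphi^a$ at $x_0$ is the action of $\gamma^{\pm1}$ on $T_hX$. It is contracting, so it has no eigenvalue $1$.

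The element $\gamma$ is semisimple, because it fixes $h$. Its connected centralizer contains $h$. The Lie algebra of this centralizer is purely of Hodge type $(0,0)$, because $\gamma$ fixes no nonzero tangent vector. So $h$ factors through its connected centre $T$, which is a $\mathbb Q$-torus. Thus $x_0$ is special.

Since $\tau$ contracts $N(\mathbb Z_p)$, we can change the lift by an element of $N(\mathbb Z_p)$ so that $\gamma'\in\tau^aM(\mathbb Z_p)$ modulo the centre. Then $b_p^{-1}Tb_p\subset M$. By the reciprocity law, the cocharacter $b_p^{-1}\mu_hb_p$ splits the Hodge–Tate filtration $z_0$. It commutes with the splitting $\mu_0$, so it equals $\mu_0$.

The local reflex field of $(T,h)$ is therefore $E$. By the reciprocity law, the inertia group of $E$ acts on $[h,b]$ through the norm of $\mu_0$ on $\mathcal O_E^\times$. This norm takes values in $K_p$. Hence $x_0\in S(\breve E)$, and its representation is of Lubin–Tate type, so crystalline.

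By Theorem 5.3, there is a disc over $W$ through $x_0$, and $g$ is isomorphic to it. So $g$ is defined over $W$, and so is $f=(\Phi^n)^*g$. ∎

**Proposition 7.3.** *Every disc is defined over $W$.*

*Proof.* Let $f$ be a disc over $\mathcal O$, with $L/\breve E$ Galois. By Proposition 6.3, it is a completed local ring of a chart $(U,F)$ over $\mathcal O$ with connected special fibre.

Let $\sigma\in\operatorname{Gal}(L/\breve E)$. By formal étaleness, there is a unique $\sigma$-semilinear automorphism $\sigma_U$ of $\widehat U$ and its aperture that is the identity modulo $\varpi$. On each completed local ring $R\otimes_W\mathcal O$, it acts through the second factor.

The special fibre has an ordinary point by (A3). On the tube of that point, $F$ and $F\circ\sigma_U$ agree, together with their isomorphisms of torsors, by Lemma 7.2. By Lemma 2.1 they agree on the whole generic fibre of $\widehat U$. Hence $f$ is Galois invariant and descends. ∎

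## 8. Gluing and properness

In this section, families and charts are over $\mathcal O_E$.

**Lemma 8.1.** *For a family $(P,F)$ and a chart $U$, let $Y(P,U)$ be the normalization of the closure of $P[1/p]\times_SU[1/p]$ in $P\times U$. Then $Y(P,U)\to P$ is étale. As $U$ varies, these maps cover $P$.*

*Proof.* Both statements are clear on the generic fibre. Let $(y,u)$ be a $k$-point of the closure. Let $A$ and $R$ be the completed local rings of $P_W$ and $U_W$ at $y$ and $u$, and let $f$ be the disc at $u$. The completion $T\subset\operatorname{Spec}(A\widehat\otimes_WR)$ of the closure is flat over $W$ and has pure dimension $\dim A$. Its generic fibre is regular.

Take an irreducible component of $T$, and a closed point $(a,b)$ of its generic fibre. Since $F(a)=f(b)$, the apertures at $a$ and $b$ are isomorphic by (A2). The reduction of this isomorphism defines a classifying map $c:\operatorname{Spec}A\to\operatorname{Spec}R$ with $c(a)=b$. Lemma 2.1 gives $F=f\circ c$. So the graph of $c$ is a component of $T$ through the regular point $(a,b)$, and it equals the chosen component.

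By excellence, the completed local rings of $Y(P,U)$ above $(y,u)$ are the normalizations of these components. Each is isomorphic to $A$. This proves étaleness.

Given $y$, choose any classical point $a$ in its tube. Then $F(a)$ lies on a disc. By Propositions 7.3 and 6.3, this disc comes from a chart. So $y$ is in the image. ∎

Let $\mathscr U$ be the disjoint union of a set of representatives of all charts, and put $\mathscr R=Y(\mathscr U,\mathscr U)$. It is finite over $\mathscr U\times\mathscr U$ and étale over each factor. The groupoid operations extend from the generic fibre, by normality and finiteness. So
$$\mathscr S=[\mathscr U/\mathscr R]$$
is a smooth separated Deligne–Mumford stack with generic fibre $S$. It has the following properties.

* The apertures on the charts descend, by (A2), to a versal aperture on $\widehat{\mathscr S}$.
* For every family $(P,F)$, the map $F$ extends to $P\to\mathscr S$, by Lemma 8.1.
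* Every point of $S(\overline E)$ extends to $\mathscr S$ over some $\mathcal O$, by Lemma 7.1.
* The stabilizer of a $k$-point acts faithfully on its aperture. Indeed, if the automorphism of the aperture is trivial, then $c$ is the identity in the proof above.

**Proposition 8.2.** *The stack $\mathscr S$ is proper over $\mathcal O_E$.*

*Proof.* Suppose that it is not quasi-compact. Choose an ultrafilter on the set $\{\bar x_i\}$ of isomorphism classes of $k$-points that contains the complement of every quasi-compact open. Lift each $\bar x_i$ to $\mathscr S(W)$, with generic point $x_i\in S(\breve E)$.

Let $W^*$ and $k'$ be the ultrapowers of $W$ and $k$. The ring $W^*$ is a henselian valuation ring. Its localization $W^*[1/p]$ is henselian, with residue field $W(k')[1/p]$. Since $S$ is projective, the $x_i$ define $x^*\in S(W^*[1/p])$. Let $x\in S(W(k')[1/p])$ be its specialization.

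The point $x$ is crystalline. To see this, choose compatible smooth affine atlases of the quasi-compact stacks $\mathrm{BT}_n$, and lift the apertures of the $x_i$ to them. Their ultraproduct gives an aperture over $W(k')$. Modulo each $p^n$, the given isomorphisms of étale torsors pass to $\operatorname{Frac}W^*$. They extend to the valuation ring $W^*[1/p]$ and specialize to its residue field. So this aperture realizes $x^*\mathbb P_S$.

By Theorem 5.3 and Proposition 6.3, there is a family $(P,F)$ over $\mathcal O_E$ and a point $y\in P(W(k'))$ with $F(y)=x$. The map $F$ is smooth at the generic point of $y$, because an étale disc factors through it. By Hensel's lemma, $x^*$ lifts to a point of $P(W^*[1/p])$ specializing to $y$. This point lies in $P(W^*)$, since $W^*$ is the preimage of $W(k')$.

By Łoś's theorem, $x_i\in F(P(W))$ for almost all $i$. So almost all $\bar x_i$ lie in the quasi-compact image of $P\to\mathscr S$. This contradicts the choice of ultrafilter.

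Thus $\mathscr S$ is of finite type. By Chow's lemma, choose a proper surjection $Y\to\mathscr S$ with $Y$ flat and quasi-projective. Let $\overline Y$ be a flat projective closure. Since $Y[1/p]$ is proper, $\overline Y\setminus Y$ lies in the special fibre. A closed point of this set would be the specialization of an $\overline E$-point of $Y$. But every such point extends to $\mathscr S$, and hence to $Y$. So $Y=\overline Y$. ∎

Let $S'\to S$ be a prime-to-$p$ Hecke map. Charts of $S'$ are charts of $S$, so we get an étale map $\mathscr S'\to\mathscr S$. It is proper and injective on stabilizers, hence finite étale. In particular, the $\ell$-adic sheaves $V_\ell$ extend to $\mathscr S$ for all $\ell\ne p$. The aperture gives convergent $F$-isocrystals $V_{\rm cris}$.

## 9. The model is a projective scheme

**Proposition 9.1.** *Assertion (3) of the Main Theorem holds for the stack $\mathscr S$.*

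*Proof.* Let $\bar x\in\mathscr S(\mathbb F_q)$ be ordinary. Lift it to a $W(\mathbb F_q)$-point with generic point $x$. The points $\varphi^n(x)$ have the same rational Galois representations as $x$, at all primes. The set $\mathscr S(\mathbb F_q)$ has finitely many isomorphism classes.

Each $\varphi^n(x)$ also extends over $W(\mathbb F_q)$. Indeed, it is crystalline, so it extends over $W$ by Theorem 5.3, and the extension descends because $\mathscr S$ is separated. By Lemma 7.2, a subsequence converges to a special point $x_0$. We may take a subsequence with constant reduction. The lifts of a given reduction form a compact set, so $x_0$ has the same reduction.

At a special point, the reciprocity law shows that the $\ell$-adic and crystalline Frobenius elements are conjugate to one rational element of the special torus in $\mathbf G^c$. This proves the assertion at $\bar x$.

Now let $\bar x\in\mathscr S(\mathbb F_q)$ be arbitrary. Lift it to a rational point of a smooth atlas. Choose a smooth curve through this point that meets the dense ordinary locus. By properness, the map from the curve to $\mathscr S$ extends over the missing places after finite extensions of their local fields. By weak approximation, we can realize these extensions by a cover that still has a rational point above $\bar x$. So we may assume that the curve is proper. Then $V_{\rm cris}$ is overconvergent on it.

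A lisse sheaf and an overconvergent $F$-isocrystal on a smooth curve that have the same rational Frobenius polynomials on a dense open have the same ones everywhere. This follows from the existence and uniqueness of companions [Ab; Ke, §3]. It gives the assertion at $\bar x$. ∎

**Corollary 9.2.** *The stack $\mathscr S$ is an algebraic space.*

*Proof.* Let $\gamma$ be an automorphism of $\bar x\in\mathscr S(k)$. Choose $\mathbb F_q$ over which both are defined. Twisting by $\gamma$ gives a point of $\mathscr S(\mathbb F_{q^n})$ for each $n\ge1$. By Proposition 9.1,
$$\operatorname{tr}(\gamma\,\mathrm{Fr}_q^n\mid V_\ell)=\operatorname{tr}(\gamma\,\mathrm{Fr}_q^n\mid V_{\rm cris})\in\mathbb Q\qquad(n\ge1).$$
Both sequences satisfy the same rational linear recurrence with nonzero constant term. So they also agree for $n=0$.

Applying this to the powers of $\gamma$, we see that $\gamma$ has the same characteristic polynomial on all $V_\ell$ and on $V_{\rm cris}$. On the $V_\ell$ it acts through one element of the neat group $K^p$. Its eigenvalues are roots of unity, so they all equal $1$. Taking $V$ faithful, we find that $\gamma$ acts trivially on the isocrystal, and hence on the aperture. So $\gamma=1$. ∎

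**Proposition 9.3.** *The relative canonical bundle $\omega$ of $\mathscr S$ is ample.*

*Proof.* It suffices to treat a connected component $Y$ of $\mathscr S_k$. By semicontinuity, $\omega$ is big on $Y$. So every rational function on $Y$ is a ratio of two sections of a power of $\omega$. By versality, $\Omega_Y^1$ is pulled back from the stack of $\mathcal G$-zips.

We first show that no complete integral curve $\Gamma\subset Y$ lies in a single zip stratum. The reduced automorphism group of a zip is an extension of a finite group by a unipotent group [PWZ]. So, on a finite cover of such a curve, every bundle $\operatorname{Sym}^j\Omega_Y^1\otimes\omega^m$ becomes an iterated extension of trivial bundles. A nonzero section of such a bundle vanishes nowhere.

Let $\sigma\ne0$ be a section of $\omega^m$ on $Y$, and let $j$ be its least order of vanishing at a point of $\Gamma$. Its $j$-jet along $\Gamma$ is a nonzero section of $\operatorname{Sym}^j\Omega_Y^1\otimes\omega^m|_\Gamma$. So $\sigma$ has order exactly $j$ at every closed point of $\Gamma$. Hence all these points define the same order valuation on $k(Y)$. This contradicts the separatedness of $Y$.

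The character $\chi$ of $\omega$ is ample in the sense of [GK]. Up to sign it is $\frac12\sum_\alpha\langle\alpha,\mu\rangle\alpha$. Thus $|\langle\chi,\beta^\vee\rangle|$ is either $0$ or $\frac14\kappa(\beta^\vee,\beta^\vee)$, where $\kappa$ is the Killing form. So $\chi$ is quasi-constant. For such characters and every $p$, Goldring and Koskivirta [GK] construct Hasse invariants: on the closure of each zip stratum, some positive power of $\omega$ has a section whose nonvanishing locus is exactly that stratum.

Let $Y'\subset Y$ be closed and integral of positive dimension. The Hasse invariant of its generic stratum is nonzero on $Y'$. It vanishes somewhere on $Y'$, by the statement about curves. Induction on dimension gives $(\omega^{\dim Y'}\cdot Y')>0$. The Nakai–Moishezon criterion for algebraic spaces [Ko, Theorem 3.11] shows that $\omega$ is ample. ∎

**Proof of the Main Theorem.** By Proposition 8.2, Corollary 9.2 and Proposition 9.3, $\mathscr S$ is a smooth projective scheme. Its versal aperture gives (1), and Proposition 9.1 gives (3).

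It remains to check the four conditions of [DY, Definition 4.3]. The extension property for discrete valuation rings follows from properness. The finite étale Hecke maps were constructed in §8. The shtuka of the aperture extends the shtuka on $S$, by (A1). The completed local rings are universal deformation rings, so (A4) identifies them, together with their shtukas, with the completions of the integral local Shimura varieties. This proves (2). ∎
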